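\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\def\Lie{\mathop{\rm Lie}\nolimits}
\def\Vol{\mathop{\rm Vol}\nolimits}
\def\Supp{\mathop{\rm Supp}\nolimits}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\let\ep=\varepsilon

\begin{document}
\title[Exponentials on parabolic manifolds]{The Borel--Bloch--Ax--Lindemann Theorem\\ for Parabolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of Borel, Bloch--Ochiai and Ax--Lindemann have a common form: if $f$ is an entire curve or an algebraic variety in the Lie algebra of a semi-abelian variety, then the Zariski closure of $\exp f$ is a coset. P\u aun and Sibony extended the abelian case to parabolic Riemann surfaces with small Euler characteristic.

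We prove the statement for every semi-abelian variety and every source on which bounded plurisubharmonic functions are constant. Nothing is assumed about the dimension, topology or curvature of the source, or about the growth of $f$. We obtain the same extension of the theorem of Siu--Yeung and Noguchi on maps omitting a divisor, for maps which lift to the universal covering of the complement. The proofs use neither jet differentials nor the logarithmic derivative lemma. They rest on a Hardy inequality which holds on all curves, and for all closed positive forms, with the same constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a semi-abelian variety, that is, an algebraic group which is an extension of an abelian variety by $(\bC^\star)^r$. Its universal covering is the map $\exp:\Lie(G)\to G$. A \emph{coset} is a translate of a semi-abelian subvariety.

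For every entire curve $f:\bC\to \Lie(G)$, the Zariski closure of $\exp f(\bC)$ is a coset. This is due to Borel \cite{Borel} for $(\bC^\star)^r$, to Bloch, Ochiai, Kawamata and Green--Griffiths \cite{Bloch, Och, Kawa, GrG} for abelian varieties, and to Noguchi \cite{Nog81} in general. The Ax--Lindemann theorem \cite{Ax} is the same assertion for an irreducible algebraic subvariety of $\Lie(G)$.

The value distribution proofs differentiate $f$, and on a general source this has a topological cost. P\u aun and Sibony \cite{PS} developed the theory for a parabolic Riemann surface $\cY$. They proved a Bloch theorem for maps $\varphi$ from $\cY$ to a compact torus under the hypothesis
\[
\mathfrak X(r)=o\big(T_\varphi(r)\big),\tag{$\dagger$}
\]
where $\mathfrak X$ is a weighted Euler characteristic of $\cY$ and $T_\varphi$ is the Nevanlinna characteristic. They deduced an Ax--Lindemann theorem for certain transcendental varieties containing enough curves of finite Euler characteristic \cite[\S 5.1]{PS}. Later extensions of Nevanlinna theory likewise involve ramification or curvature of the source, see e.g.\ \cite[\S 6]{Nog22}, \cite{Der}, \cite{Dong}.

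For maps to $G$ some hypothesis is necessary, since every algebraic curve is parabolic. For maps to $\Lie(G)$ there is evidence that none is needed. Lyons--McKean \cite{LM} and McKean--Sullivan \cite{MS} showed that the curve $e^x+e^y=1$ is not parabolic. Neither is a $\bZ^k$-covering of a compact Riemann surface when $k\geq 3$, cf.\ \cite{LS}. Hence these surfaces receive no non-constant map from a parabolic one. Both results use linear potential theory on the target, which has to be a curve. In this article we treat targets of any dimension.

\begin{defn}
A connected complex manifold $\cY$ is parabolic if every bounded plurisubharmonic (psh) function on $\cY$ is constant.
\end{defn}

For Riemann surfaces this is the usual notion. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a semi-abelian variety and let $f:\cY\to\Lie(G)$ be a holomorphic map, where $\cY$ is a parabolic manifold. Then the Zariski closure of $\exp f(\cY)$ is a coset. If $G$ is instead a compact complex torus, this closure is a translate of a subtorus.
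\end{theorem}

Every proper coset of $(\bC^\star)^r$ is contained in a level set of a non-trivial character, so we obtain the next statement.

\begin{corollary}\label{borel}
Let $f_1,\dots,f_r$ be holomorphic functions on a parabolic manifold which are $\bQ$-linearly independent modulo constants. Then $e^{f_1},\dots,e^{f_r}$ are algebraically independent over $\bC$.
\end{corollary}

To our knowledge this is new already for Riemann surfaces and the equation $e^{f_1}+e^{f_2}+e^{f_3}=1$.
\medskip

The second classical degeneracy theorem for $G$ concerns entire curves which omit a divisor. It was conjectured by Lang and Griffiths, and proved by Siu--Yeung \cite{SY} and Noguchi \cite{Nog98}. It admits the same extension.

\begin{theorem}\label{lang}
Let $D$ be an effective algebraic divisor on a semi-abelian variety $G$, and let $\Theta$ be an entire function on $\Lie(G)$ with divisor $\exp^\star D$. Let $\cY$ be parabolic and let $f:\cY\to\Lie(G)$ be holomorphic. If $\Theta\circ f=e^u$ for some $u\in\cO(\cY)$, then the Zariski closure of $\exp f(\cY)$ is a coset disjoint from $D$.
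\end{theorem}

The hypothesis holds for any map $\cY\to G\setminus D$ which lifts to the universal covering of $G\setminus D$. In particular, if $D$ is an ample divisor on an abelian variety, every holomorphic map from $\cY$ to this covering is constant.

We will deduce Theorem \ref{main} from a stronger statement about the graph of the exponential. For $\cY=\bC$ it was proved by Noguchi in his work on the analytic Ax--Schanuel theorem \cite[\S 4]{Nog22}.

\begin{theorem}\label{graph}
Let $G$ be semi-abelian, let $\cY$ be parabolic, and let $f:\cY\to\Lie(G)$ be holomorphic and non-constant. Then the Zariski closure of the image of $(f,\exp f)$ in $\Lie(G)\times G$ is invariant under a non-zero semi-abelian subvariety of $G$, acting on the second factor.
\end{theorem}

These results come from a Hardy inequality, Theorem \ref{hardy}, which also applies to non-parabolic sources. For curves it takes the following form.

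\begin{theorem}\label{area}
Let $X$ be an irreducible subvariety with finite stabilizer of a semi-abelian variety $G$. There exist an algebraic subset $X'\subsetneq X$ and a continuous semi-positive $(1,1)$-form $\omega_X$ on $\Lie(G)$, positive definite at the points of $\exp^{-1}(X\setminus X')$, such that
\[
\int_S h^2 f^\star\omega_X\leq \int_S dh\wedge d^ch
\]
for every Riemann surface $S$, every holomorphic map $f:S\to\exp^{-1}(X)$ and every compactly supported Lipschitz function $h$ on $S$.
\end{theorem}

Thus the area of a compact subset of $S$ is bounded by its capacity. When $S$ is the disk, finer information is given by Yamanoi's form of the Bloch principle \cite{Yam}. The point here is that the topology of $S$ plays no role.
\medskip

Let us indicate the mechanism. Write $(z,w)$ for the abelian and toric coordinates of $\Lie(G)$. If the Hardy inequality fails, most of the area is carried by pieces of curves which are close to orbits of $(z,w)\mapsto(\zeta z,\zeta^2w)$. We expand an equation of $X$ as a sum of exponentials with theta coefficients. In some sector of such an orbit one group of terms dominates, so this group must almost cancel. This forces either a subharmonic function to be too negative, or a theta function to vanish along a line. Both are impossible away from a proper algebraic subset, which we remove by means of a weight.

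Several ingredients are classical. Deriving an $L^2$ inequality from a one-form controlled by its own differential goes back to Donnelly--Fefferman \cite{DF} and Gromov \cite{Gro}. The comparison of dominant terms is standard for exponential sums. Lemma \ref{indep} is a variant of the Kolchin--Ostrowski theorem \cite{Kol}, and the function in Lemma \ref{corr} is of the kind used for domains of finite type \cite{Cat}.

Section 2 contains the preliminaries. The Hardy inequality is proved in Section 3, and Theorems \ref{main}, \ref{lang} and \ref{graph} in Section 4. In Section 5 we prove Theorem \ref{area}, derive a lower bound for the volume of transcendental varieties, and discuss examples.

\section{Preliminaries}

\subsection{Dirichlet forms}
We put $d^c=\frac{\sqrt{-1}}{4\pi}(\overline\partial-\partial)$. Let $M$ be a complex manifold of dimension $n$, and let $T$ be a smooth closed semi-positive $(n-1,n-1)$-form on $M$. For a Riemann surface we take $T=1$. Given real functions $u,v$, we define the measures
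\[
\langle du,dv\rangle:=du\wedge d^cv\wedge T,\qquad |du|^2:=\langle du,du\rangle,\qquad \Delta u:=dd^cu\wedge T.
\]
The pairing is symmetric and semi-positive, and the usual product and chain rules hold. A \emph{test function} is a real Lipschitz function with compact support. If $h$ is a test function and $u$ is smooth, then
\begin{equation}\label{stokes}
\int h\,\Delta u=-\int\langle dh,du\rangle .
\end{equation}
If $\zeta=|\zeta|e^{i\phi}$ is a holomorphic function without zeros, then $\Delta\phi=0$ and $|d\phi|^2=\big|d\log|\zeta|\big|^2$.

Our manifolds $M$ will come with a holomorphic map to a fixed target, and we omit this map when pulling back functions. An inequality between $(1,1)$-forms on the target gives an inequality between measures on $M$ with the same constant. For this reason the constants in Section 3 do not depend on $M$, $T$ or the map.

\subsection{Parabolic manifolds}
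A Hardy inequality which is uniform in $T$ produces bounded psh functions.

\begin{proposition}\label{crit}
Let $M$ be a connected Stein manifold of dimension $n\geq 1$, and let $B\Subset M$ be a coordinate ball with Euclidean form $\beta$. Assume that there is a constant $C_0$ such that
\begin{equation}\label{loch}
\int_Bh^2\,\beta\wedge T\leq C_0\int_\Omega|dh|^2
\end{equation}
for every open set $\Omega\supset B$, every form $T$ on $\Omega$ as above and every test function $h$ on $\Omega$. Then some bounded psh function on $M$ is non-constant on $B$.
\end{proposition}

\begin{proof}
Choose a closed ball $K$ and an open ball $B'$ with $K\subset B'\Subset B$. Let $(\Omega_k)$ be an exhaustion of $M$ by strictly pseudoconvex domains containing $B$, and let $u_k$ be the relative extremal function of $K$ in $\Omega_k$. We use the following standard facts, cf.\ \cite{BT}. The function $u_k$ is psh and continuous, takes values in $[-1,0]$, equals $-1$ on $K$ and tends to $0$ at $\partial\Omega_k$. The measure $(dd^cu_k)^n$ is supported in $K$ and has mass $m_k>0$. If $T_k:=(dd^cu_k)^{n-1}$, then
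\[
\int_{\Omega_k}du_k\wedge d^cu_k\wedge T_k=m_k .
\]

The $u_k$ decrease to a bounded psh function on $M$. Suppose that it is constant on $B$. Then $a_k:=\sup_{B'}(u_k+1)$ tends to $0$, by Dini's theorem. With $\chi$ smooth, supported in $B'$ and equal to $1$ on $K$, we get
\begin{equation}\label{cln}
m_k=\int(u_k+1)\,dd^c\chi\wedge T_k\leq Ca_k\int_{B'}\beta\wedge T_k .
\end{equation}

Fix $k$ with $a_k<1/8$. By Richberg's theorem \cite{Rich}, $u_k$ is a uniform limit of smooth psh functions $u^\nu$ on $\Omega_k$. We apply \eqref{loch} to
\[
T=(dd^cu^\nu)^{n-1},\qquad h=\max(-u^\nu-1/2,\,0).
\]
For large $\nu$ the function $h$ is at least $1/4$ on $B'$, and it is supported in the compact set $\{u_k\leq -1/4\}$. The currents $T$ and $du^\nu\wedge d^cu^\nu\wedge T$ converge weakly to the corresponding currents for $u_k$ \cite{BT}. Therefore
\[
\int_{B'}\beta\wedge T_k\leq 16C_0m_k .
\]
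For large $k$ this contradicts \eqref{cln}.
\end{proof}

A parabolic manifold need not be Stein. The next lemma takes care of this.

\begin{lemma}\label{stein}
Let $\cY$ be parabolic and let $f:\cY\to\bC^N$ be holomorphic and non-constant. There exist a connected Stein manifold $M$ of positive dimension, a holomorphic immersion $F:M\to\bC^N$ and a non-empty open set $U\subset M$ such that:
\begin{enumerate}
\item[(a)] an entire function vanishes on $f(\cY)$ if and only if it vanishes on $F(M)$;
\item[(b)] every bounded psh function on $M$ is constant on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be the generic rank of $f$. Choose a linear map $p:\bC^N\to\bC^n$ such that $p\circ f$ is a submersion on the complement $\cY^0$ of a proper analytic subset. Near $y\in\cY^0$ we have $f=\gamma_y\circ p\circ f$ for a unique germ $\gamma_y$ of a holomorphic map from $\bC^n$ to $\bC^N$.

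Since $\cY^0$ is connected, these germs lie in one connected component $M$ of the \'etal\'e space of $\cO_{\bC^n}^N$. This Riemann domain is the domain of existence of a family of germs, so it is Stein by the theorems of Cartan--Thullen and Oka, cf.\ \cite[\S 5.4]{Hor}. Let $F$ be the evaluation map. It is an immersion because $p\circ F$ is the projection $M\to\bC^n$.

The map $y\mapsto\gamma_y$ is a holomorphic submersion, and we let $U$ be its image. Then $F(U)=f(\cY^0)$, which gives (a). A bounded psh function on $M$ pulls back to $\cY^0$ and extends to $\cY$, which gives (b).
\end{proof}

\subsection{Theta functions}
Let $E$ be a complex vector space with a positive definite Hermitian form $(\cdot,\cdot)$, linear in the first variable. Let $\Lambda\subset E$ be a lattice on which ${\rm Im}(\cdot,\cdot)$ takes values in $\pi\bZ$. A \emph{theta function} with multiplier $\chi:\Lambda\to U(1)$ is an entire function such that
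\[
\theta(u+\lambda)=\chi(\lambda)\,e^{(u,\lambda)+|\lambda|^2/2}\,\theta(u),\qquad \lambda\in\Lambda .
\]
These functions form a finite dimensional space $\cV_\chi$, and $|\theta(u)|^2e^{-|u|^2}$ is periodic. They represent the sections of the ample line bundles on $E/\Lambda$ with the given polarization \cite{Mum}.

In this subsection we fix a unit vector $\mathbf e\in E$, and we assume that \emph{the image of $\bC\mathbf e$ is Zariski dense in $E/\Lambda$}. We write $u=s\mathbf e+u'$ with $u'\perp \mathbf e$.

\begin{lemma}\label{indep}
Let $\theta_1,\dots,\theta_m$ be non-zero theta functions with distinct multipliers. Then $\theta_1+\dots+\theta_m$ does not vanish identically on any line $L$ parallel to $\mathbf e$.
\end{lemma}

\begin{proof}
Let $K$ be the field of rational functions on $E/\Lambda$. Since the image of $L$ is Zariski dense, the $\theta_i$ and the non-zero elements of $K$ restrict to non-zero meromorphic functions on $L$.

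Suppose that there is a relation $\sum_{i\in J}k_i\theta_i=0$ on $L$ with $k_i\in K\setminus\{0\}$, and take $J\neq\emptyset$ minimal. It has at least two elements. Fix $j\in J$ and put $\varphi_i=k_i\theta_i/k_j\theta_j$. Lattice translations multiply $\varphi_i$ by constants of modulus one, so $\partial_s\varphi_i/\varphi_i\in K$. Differentiating $\sum\varphi_i=0$ along $L$ gives a shorter relation. By minimality $\partial_s\varphi_i=0$ on $E$ for all $i$.

The divisor of $\varphi_i$ thus descends to a divisor on $E/\Lambda$ which is invariant under a Zariski dense subgroup, and so it is zero. Hence $\varphi_i$ is entire with periodic modulus, and therefore constant. For $i\neq j$ this contradicts the assumption on the multipliers.
\end{proof}

Let $\cV$ be a finite direct sum of spaces $\cV_\chi$ with distinct multipliers, viewed as a space of functions on $E$. We give it a Hermitian norm for which the sum is orthogonal, and we put $\omega_{FS}=dd^c\log\|\theta\|^2$ on $\bP(\cV)$. On $E\times\bP(\cV)$ we consider the bounded function
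\begin{equation}\label{defa}
a(u,[\theta]):=\frac{|\theta(u)|^2e^{-|u|^2}}{\|\theta\|^2}.
\end{equation}

\begin{lemma}\label{corr}
There exist a smooth function $\psi$ on $E\times\bP(\cV)$ with bounded gradient and a constant $C$ such that
\[
dd^c\psi\geq(1-Ca)\,dd^c|s|^2-C\big(dd^c|u'|^2+\omega_{FS}\big).
\]
\end{lemma}

\begin{proof}
Let $\nabla=\partial_s-\overline s$ and $a_j=|\nabla^j\theta(u)|^2e^{-|u|^2}/\|\theta\|^2$, so that $a_0=a$. The operator $\nabla$ preserves the transformation law of theta functions. Hence
\[
a_j(u+\lambda,[\theta])=a_j(u,[R_\lambda\theta]),
\]
where $R_\lambda$ is the unitary operator acting by $\chi(\lambda)$ on $\cV_\chi$. In particular each $a_j$ has bounded derivatives of every order.

If all the $a_j$ vanished at $(u,[\theta])$, then $\theta$ would vanish on $u+\bC\mathbf e$, which is excluded by Lemma \ref{indep}. By compactness, there are $m\geq1$ and $c>0$ such that $a_0+\dots+a_m\geq c$ everywhere.

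From $\partial_{\overline s}\nabla^j\theta=-j\nabla^{j-1}\theta$ we obtain
\[
\partial_s\partial_{\overline s}\,a_j=a_{j+1}-(2j+1)a_j+j^2a_{j-1}\geq a_{j+1}-(2j+1)a_j .
\]
Define $\kappa_{m-1}=1$ and $\kappa_{j-1}=1+(2j+1)\kappa_j$, and put $\psi=\frac2c\sum_{j<m}\kappa_ja_j$. Then
\[
\partial_s\partial_{\overline s}\,\psi\geq\frac2c\,(a_1+\dots+a_m-\kappa_0a_0)\geq 2-Ca .
\]
The other coefficients of $dd^c\psi$ are bounded, and we absorb the mixed terms by the Cauchy--Schwarz inequality.
\end{proof}

\section{The Hardy Inequality}

\subsection{Exponential sums}
Let $E$ and $\Lambda$ be as above; the case $E=0$ is allowed. We write $x=(z,w)$ for the points of $\bC^N:=E\times\bC^r$. An \emph{exponential sum} is a finite sum
\begin{equation}\label{sum}
\Theta(x)=\sum_jP_j(x)\,\theta_j(z)\,e^{\ell_j(w)},
\end{equation}
where the $P_j$ are polynomials and the $\ell_j$ are linear forms. Each $\theta_j$ is either a theta function, and then we put $d_j=1$, or the constant $1$, and then we put $d_j=0$.

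Let $v=(z_0,w_0)\neq0$. We denote by $E_1\subset E$ the Lie algebra of the Zariski closure of the image of $\bC z_0$ in $E/\Lambda$, so that $E_1=0$ if $z_0=0$. We divide the indices $j$ into \emph{classes} according to the value of the pair $\big(d_j|z_0|^2,\ \ell_j(w_0)\big)$. For a class $I$ we put
\[
\Theta_I(x,u):=\sum_{j\in I}P_j(x)\,\theta_j(z+u)\,e^{\ell_j(w)},\qquad u\in E_1 .
\]

\begin{defn}
Let $Z$ be a subset of $\bC^N$. A class $I$ is active if $\Theta_I$ is not identically zero on $Z\times E_1$. The vector $v$ is obstructed on $Z$ if some exponential sum vanishes on $Z$ and has an active class.
\end{defn}

We attach an entire map $c_I$ to each class. Choose an index in $I$, and denote the corresponding $\ell_j,d_j$ by $\ell_I,d_I$. Write $z=z_1+z_2$ with $z_1\in E_1$ and $z_2\perp E_1$. Let $c_I(x)$ be the function
\[
u\longmapsto\sum_{j\in I}P_j(x)\,\theta_j(u+z_2)\,e^{(\ell_j-\ell_I)(w)}
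\]
on $E_1$. There are two cases.
\smallskip

\noindent$\bullet$ If $z_0=0$ or $d_I=0$, then $c_I(x)$ is a scalar.
\smallskip

\noindent$\bullet$ Otherwise each $\theta_j(\,\cdot+z_2)$ with $j\in I$ is a theta function for $\Lambda\cap E_1$, whose multiplier does not depend on $z_2$. Thus $c_I$ takes values in a space $\cV$ of functions on $E_1$ to which Lemma \ref{corr} applies, with $\mathbf e=z_0/|z_0|$.
\smallskip

In both cases $c_I(x)=0$ if and only if $\Theta_I(x,\cdot)=0$, and
\begin{equation}\label{expand}
\Theta(x)=\sum_Ie^{\ell_I(w)}\,c_I(x)(z_1).
\end{equation}
Since $|\theta_j(u+z_2)|^2\leq Ce^{|u|^2+|z_2|^2}$, we also have
\begin{equation}\label{growth}
\log\|c_I(x)\|^2\leq |z_2|^2+2\max_{j\in I}|(\ell_j-\ell_I)(w)|+C\log(2+|x|).
\end{equation}

Next we introduce a gauge in which $w$ has the same weight as $z^2$. Let
\[
\Pi(x):=(1,\ z,\ z\otimes z,\ w),\qquad \rho:=|\Pi|=\big(1+|z|^2+|z|^4+|w|^2\big)^{1/2},
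\]
and $t:=\log\rho$. The map $\varpi:=[\Pi]$ embeds $\bC^N$ in a projective space $\bP$, and $2dd^ct$ is the pull-back of the Fubini--Study form. The points at infinity of the closure of $\varpi(\bC^N)$ are the points $[\xi_v]$, where
\[
\xi_v=(0,\ 0,\ z_0\otimes z_0,\ w_0),\qquad |z_0|^4+|w_0|^2=1 .
\]
Given $(M,T)$ and a holomorphic map $F:M\to\bC^N$, we put
\[
\eta:=\Delta t,\qquad \sigma:=\rho^{-1}\Delta\rho=\eta+|dt|^2 .
\]
Thus $\sigma$ is the total area, and $\eta$ is its angular part. For a fixed smooth function $\chi$ on $\bP$ we have
\begin{equation}\label{angle}
|d(\chi\circ\varpi)|^2\leq C\eta .
\end{equation}

\begin{theorem}\label{hardy}
Assume that every $v\neq0$ is obstructed on $Z\subset\bC^N$, and choose an obstructing sum for each $v$. There exist $\ep>0$ and finitely many maps $c_I$, attached to active classes of these sums, with the following property. The weight
\[
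W:=\prod\|c_I\|^{2\ep/\rho}
\]
is continuous and bounded on $\bC^N$, and
\begin{equation}\label{H}
\ep^2\int_Mh^2W\sigma\leq\int_MW|dh|^2
\end{equation}
for every pair $(M,T)$, every holomorphic map $F:M\to\bC^N$ with image in $Z$ and every test function $h$.
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{The basic estimate}
We will use the following lemma twice, with different weights.

\begin{lemma}\label{basic}
Let $\Psi$ be a smooth psh function on $M$ and let $h$ be a test function. Put $y=\Psi/\rho$ and $g=he^{y/2}$. Assume that $y\leq b$ on $\Supp h$, where $b\geq0$, and that
\[
\int g^2\sigma=1,\qquad\int e^y|dh|^2\leq\gamma^2,\qquad 0\leq\gamma\leq1 .
\]
Then
\[
\int g^2\big(\rho^{-1}\Delta\Psi+|y|\sigma+\eta\big)+\int|dg|^2\leq 8\gamma+2b .
\]
\end{lemma}

\begin{proof}
The product rule applied to $\Psi=\rho y$ gives
\[
\Delta y+2\langle dy,dt\rangle=\rho^{-1}\Delta\Psi-y\sigma .
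\]
We use \eqref{stokes} for the functions $h^2e^y$ and $y+2t$. The derivative of $e^y$ produces exactly the cross term in the preceding formula, so we obtain
\[
\int g^2\big(\rho^{-1}\Delta\Psi-y\sigma+2\eta+|dy|^2\big)=-2\int he^y\langle dh,\,dy+2dt\rangle .
\]
Since $\int g^2|dt|^2\leq1$, the right hand side is at most
\[
\frac12\int g^2|dy|^2+2\gamma^2+4\gamma .
\]
It remains to use $-y\geq|y|-2b$ and $|dg|^2\leq2e^y|dh|^2+\frac12g^2|dy|^2$.
\end{proof}

\subsection{The inequality near a point at infinity}
Fix $v$ with $|\xi_v|=1$ and its obstructing sum. We put
\[
\Phi_v:=\sum_{I\ {\rm active}}\log\|c_I\|^2 .
\]
This function is psh, and $\Phi_v\leq C\rho$ on $\bC^N$ by \eqref{growth}.

\begin{proposition}\label{local}
There exist a neighborhood $U_v$ of $[\xi_v]$ in $\bP$ and a constant $C$ such that
\[
\int h^2e^{\Phi_v/\rho}\sigma\leq C\int e^{\Phi_v/\rho}|dh|^2
\]
whenever $F(M)\subset Z\cap\{\Phi_v>-\infty\}$ and $\varpi\circ F(\Supp h)\subset U_v$.
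\end{proposition}

\begin{proof}
Suppose not, and put $y=\Phi_v/\rho$. There is a sequence of data $(M,T,F,h)$ such that $\varpi\circ F(\Supp h)$ shrinks to $[\xi_v]$ and, with $g=he^{y/2}$,
\[
\int g^2\sigma=1,\qquad \int e^y|dh|^2\to0 .
\]
All limits below refer to this sequence, and all $o(1)$ terms are uniform on $\Supp h$. We proceed in four steps.
\smallskip

\noindent{\sl Step 1: the area is almost radial.}
Let $\zeta=(\Pi,\xi_v)=|\zeta|e^{i\phi}$. On $\Supp h$ we have $\Pi/\rho=e^{i\phi}\xi_v+o(1)$. Hence $\rho\to\infty$ and
\begin{equation}\label{asym}
\frac w\rho=e^{i\phi}w_0+o(1),\qquad\frac z{\sqrt\rho}=\pm e^{i\phi/2}z_0+o(1).
\end{equation}
We have $z_0\in E_1$, and $\ell_j(w_0)=\ell_I(w_0)$ for $j\in I$. So \eqref{growth} gives
\begin{equation}\label{small}
\log\|c_I\|^2\leq o(1)\,\rho\qquad\text{for every class } I .
\end{equation}
In particular $y\leq o(1)$, and Lemma \ref{basic} yields
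\begin{equation}\label{zero}
\int g^2\big(\rho^{-1}\Delta\Phi_v+|y|\sigma+\eta\big)+\int|dg|^2\to0 .
\end{equation}

Let $\tau$ be a function such that $\tau-t$ is a fixed smooth function of $\varpi$ near $[\xi_v]$. By \eqref{angle}, \eqref{zero} and the Cauchy--Schwarz inequality,
\begin{equation}\label{radial}
|d\tau|^2\leq C\sigma,\qquad\int g^2\,\big|\,|d\tau|^2-\sigma\big|\to0 .
\end{equation}

\noindent{\sl Step 2: the angle $\phi$ is equidistributed.}
We may take $\tau=\log|\zeta|$ in \eqref{radial}, and then $|d\tau|^2=|d\phi|^2$. For a smooth function $\alpha$ on the circle we have $\Delta\alpha(\phi)=\alpha''(\phi)|d\phi|^2$, so
\[
\int g^2\alpha''(\phi)\,|d\phi|^2=-2\int g\,\alpha'(\phi)\langle dg,d\phi\rangle\to0 .
\]
Every smooth function of mean zero is of the form $\alpha''$. Therefore, for every smooth $\alpha$,
\begin{equation}\label{equi}
\int g^2\alpha(\phi)\,\sigma\to\frac1{2\pi}\int_0^{2\pi}\alpha .
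\end{equation}

\noindent{\sl Step 3: a dominant class.}
The trigonometric polynomials
\[
k_I(\phi):=d_I|z_0|^2+2\,{\rm Re}\big(e^{i\phi}\ell_I(w_0)\big)
\]
are pairwise distinct, by the definition of the classes. So there exist an active class $I$, an open arc and $\delta>0$ such that $k_I\geq k_J+4\delta$ on this arc for all the other active classes $J$.

For an active class $J$, put $A_J=1$ if $c_J$ is a scalar, and $A_J=a(z_1,[c_J])$ otherwise, where $a$ is given by \eqref{defa}. These functions are bounded. By \eqref{asym}, the term of index $J$ in \eqref{expand} has squared modulus
\[
A_J\,\|c_J\|^2\exp\big(\rho\,(k_J(\phi)+o(1))\big).
\]
The active terms add up to zero on $Z$. With \eqref{small}, this shows that when $\phi$ is in the arc,
\[
A_I\|c_I\|^2\leq\exp\big(\rho\,(-4\delta+o(1))\big).
\]
By \eqref{small} again, $\log\|c_I\|^2\geq\rho\,(y-o(1))$. Thus $A_I\leq e^{-2\delta\rho}$ eventually at the points where $\phi$ is in the arc and $y\geq-\delta$. Since $A_I$ is bounded, we get
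\[
A_I\leq o(1)+C|y|\qquad\text{whenever $\phi$ is in the arc.}
\]

Choose a smooth real function $\alpha$ supported in the arc, such that $\alpha^2$ has mean $1$, and put $\tilde g=g\,\alpha(\phi)$. From \eqref{zero}, \eqref{radial} and \eqref{equi} we obtain
\begin{equation}\label{sector}
\int\tilde g^2\sigma\to1,\qquad\int\tilde g^2A_I\,\sigma\to0,\qquad\int|d\tilde g|^2=O(1).
\end{equation}
If $c_I$ is a scalar, this is already a contradiction. In particular the proof is complete when $E=0$.
\smallskip

\noindent{\sl Step 4: the theta case.}
Now $z_0\neq0$. We write $z_1=s\mathbf e+z_1'$, with $\mathbf e=z_0/|z_0|$ and $z_1'\perp\mathbf e$. Both $s^2$ and $sz_1'$ are linear functions of $z\otimes z$. Hence \eqref{radial} applies to $\tau=\log|s|^2$, and $q:=z_1'/s$ is a holomorphic function of $\varpi$ which vanishes at $[\xi_v]$.

Since $\Delta|s|^2=|s|^2|d\tau|^2$ and $|s|^2/\rho\to|z_0|^2$, we have
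\begin{equation}\label{long}
\int g^2\,\big|\rho^{-1}\Delta|s|^2-|z_0|^2\sigma\big|\to0 .
\end{equation}
Moreover $\Delta|z_1'|^2\leq2|q|^2\Delta|s|^2+2|s|^2\Delta|q|^2$, where $q=o(1)$ and $\Delta|q|^2\leq C\eta$. We also have $\Delta\log\|c_I\|^2\leq\Delta\Phi_v$. Hence, by \eqref{zero},
\begin{equation}\label{trans}
\int g^2\rho^{-1}\big(\Delta|z_1'|^2+\Delta\log\|c_I\|^2\big)\to0 .
\end{equation}

Let $\psi$ be the function of Lemma \ref{corr}, pulled back by $(z_1,[c_I])$. It satisfies
\[
\Delta\psi\geq(1-CA_I)\,\Delta|s|^2-C\big(\Delta|z_1'|^2+\Delta\log\|c_I\|^2\big),
\]
\[
|d\psi|^2\leq C\big(\Delta|s|^2+\Delta|z_1'|^2+\Delta\log\|c_I\|^2\big).
\]
By \eqref{sector}, \eqref{long} and \eqref{trans} we infer that
\begin{equation}\label{pos}
\liminf\int\tilde g^2\rho^{-1}\Delta\psi\geq|z_0|^2>0,\qquad\int\tilde g^2\rho^{-1}|d\psi|^2=O(1).
\end{equation}
On the other hand, \eqref{stokes} gives
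\begin{align*}
\int\tilde g^2\rho^{-1}\Delta\psi&=-\int\tilde g\,\rho^{-1}\langle2d\tilde g-\tilde g\,dt,\ d\psi\rangle\\
&\leq\sup_{\Supp h}\rho^{-1/2}\Big(\int|2d\tilde g-\tilde g\,dt|^2\Big)^{1/2}\Big(\int\tilde g^2\rho^{-1}|d\psi|^2\Big)^{1/2}.
\end{align*}
The last two factors are bounded and the first one tends to zero. This contradicts \eqref{pos}.
\end{proof}

\subsection{Proof of Theorem \ref{hardy}}
The set of points at infinity is compact. We cover it by finitely many of the neighborhoods $U_v$, say $U_1,\dots,U_m$, with corresponding functions $\Phi_1,\dots,\Phi_m$. We put
\[
\Phi_0=0,\qquad\Phi=\Phi_1+\dots+\Phi_m,\qquad W=e^{\ep\Phi/\rho}.
\]
Since $\Phi_i\leq C\rho$, the weight $W$ is bounded. Choose smooth functions $\chi_0,\dots,\chi_m$ on $\bP$ with $\sum\chi_i^2=1$, such that $\chi_i$ is supported in $U_i$ for $i\geq1$ and $\chi_0\circ\varpi$ has compact support in $\bC^N$. The constants below do not depend on $\ep\in(0,1)$.

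Assume first that $\Phi\circ F$ is finite on $M$, and that \eqref{H} fails for some $h$. Put $g=hW^{1/2}$ and normalize so that $\int g^2\sigma=1$. Lemma \ref{basic} applies with $\Psi=\ep\Phi$, $\gamma=\ep$ and $b=C\ep$. It gives
\begin{equation}\label{glob}
\int g^2\eta+\int|dg|^2\leq C\ep,\qquad\int g^2\,\frac{|\Phi|}\rho\,\sigma\leq C .
\end{equation}
We have $\sum|\Phi_i|\leq|\Phi|+C\rho$. So Jensen's inequality for the probability measure $g^2\sigma$ shows that
\begin{equation}\label{jensen}
\sum_{i=0}^m\int(g\chi_i)^2e^{\Phi_i/\rho}\sigma\geq\int g^2\exp\Big(-\sum_i\frac{|\Phi_i|}\rho\Big)\sigma\geq e^{-C}.
\end{equation}

For $i\geq1$ we apply Proposition \ref{local} to $g\chi_i$. By \eqref{angle} and \eqref{glob},
\[
\int(g\chi_i)^2e^{\Phi_i/\rho}\sigma\leq C\int|d(g\chi_i)|^2\leq C\int|dg|^2+C\int g^2\eta\leq C\ep .
\]
Since $t$ is strictly psh, we have $\sigma\leq C\eta$ on the support of $\chi_0$. So the term $i=0$ is also at most $C\ep$. For $\ep$ small enough this contradicts \eqref{jensen}, and \eqref{H} follows.

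In general we may suppose that $M$ is connected. Consider the analytic set $\Sigma=\{\Phi\circ F=-\infty\}$. If $\Sigma=M$, both sides of \eqref{H} vanish. Otherwise $\Sigma$ has zero capacity for a smooth Riemannian metric. Then $h$ is a limit in the Sobolev space $H^1$ of test functions on $M\setminus\Sigma$ supported in $\Supp h$. Since $T$ is smooth and $W$ is bounded, \eqref{H} passes to the limit.\qed

\section{Bloch--Ax--Lindemann Theorem}

The results of the two preceding sections combine as follows.

\begin{theorem}\label{const}
Let $\cY$ be parabolic and let $f:\cY\to E\times\bC^r$ be holomorphic. If every $v\neq0$ is obstructed on $f(\cY)$, then $f$ is constant.
\end{theorem}

\begin{proof}
Suppose not, and take $M,F,U$ as in Lemma \ref{stein}. By property (a), every $v\neq0$ is obstructed on $Z=F(M)$. Let $W$ be given by Theorem \ref{hardy}. Since $M$ is connected, $W\circ F$ vanishes only on a proper analytic subset. Choose a coordinate ball $B\Subset U$ whose closure avoids this subset.

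The function $t$ is strictly psh and $F$ is an immersion, so $W\sigma\geq c\,\beta\wedge T$ on $B$, with $c>0$ independent of $T$. As $W$ is bounded, inequality \eqref{H} on the open subsets of $M$ implies \eqref{loch}. By Proposition \ref{crit}, some bounded psh function on $M$ is non-constant on $B$. This contradicts property (b).
\end{proof}

\subsection{Zariski closures}
Let $G$ be semi-abelian, with abelian quotient $A=E/\Lambda$. The extension is given by $r$ line bundles in ${\rm Pic}^0(A)$, that is, by $r$ unitary characters of $\Lambda$. Thus $G$ is the quotient of $E\times(\bC^\star)^r$ by $\Lambda$, which acts on the second factor through these characters. We identify $\Lie(G)$ with $E\times\bC^r$, so that $\exp(z,w)$ is the class of $(z,e^w)$.

Let $L$ be a line bundle on $A$. An algebraic section of its pull-back to $G$ is a finite sum of eigenvectors for $(\bC^\star)^r$. It is therefore represented by
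\begin{equation}\label{section}
\sum_{k\in\bZ^r}\theta_k(z)\,e^{k\cdot w},
\end{equation}
where $\theta_k$ represents, in the Appell--Humbert normalization, a section of a twist of $L$ by an element of ${\rm Pic}^0(A)$. If $L$ is ample and $E$ carries the corresponding Hermitian form, the $\theta_k$ are theta functions in the sense of Section 2.

\begin{proof}[Proof of Theorem \ref{graph}]
Let $\Gamma\subset\Lie(G)\times G$ be the Zariski closure in question. The projection of $\Lie(G)\times G$ to $A$ is an affine morphism. So for $L$ sufficiently ample, $\Gamma$ is cut out by sections of the pull-back of $L$. These have the form \eqref{section} with polynomial coefficients. On the graph of $\exp$ they become exponential sums \eqref{sum} which vanish on $f(\cY)$.

By Theorem \ref{const}, some $v=(z_0,w_0)\neq0$ is not obstructed on $f(\cY)$. Then none of these sums has an active class. For $x\in f(\cY)$ and $\zeta\in\bC$ we get
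\[
\sum_jP_j(x)\,\theta_j(z+\zeta z_0)\,e^{\ell_j(w+\zeta w_0)}=\sum_Ie^{\zeta\ell_I(w_0)}\,\Theta_I(x,\zeta z_0)=0 .
\]
This means that $\big(x,\exp(x+\zeta v)\big)\in\Gamma$. By Zariski density, $\Gamma$ is invariant under $\exp(\bC v)$. The identity component of the stabilizer of $\Gamma$ in $G$ is the required subvariety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the Zariski closure of $\exp f(\cY)$, and let $H$ be the identity component of its stabilizer. Consider the induced map $\overline f:\cY\to\Lie(G/H)$. The Zariski closure of $\exp\overline f(\cY)$ is $X/H$, which has finite stabilizer.

Let $G$ be semi-abelian. If $\overline f$ were non-constant, Theorem \ref{graph} and projection to the second factor would make the stabilizer of $X/H$ infinite. So $\overline f$ is constant, and $X$ is a translate of $H$.

If $G$ is a compact torus, Ueno's theorem \cite[Theorem 10.9]{Ueno} shows that $X/H$ lies in a translate of an abelian subvariety of $G/H$. The preceding case then applies to $\overline f$.
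\end{proof}

\subsection{Omitted divisors}

\begin{proof}[Proof of Theorem \ref{lang}]
Two entire functions with the same divisor differ by an exponential, so the hypothesis does not depend on the choice of $\Theta$.

By Theorem \ref{main} the Zariski closure is a coset, and it is not contained in $D$. After restricting to this coset, we may assume that $\exp f(\cY)$ is Zariski dense in $G$, and we must show that $D=0$. Suppose that $D\neq0$. Dividing by the identity component of the stabilizer of $D$, we may also assume that this stabilizer is finite.

The variety $G$ is Zariski open in a vector bundle over $A$. Hence $\cO(D)$ is the pull-back of a line bundle $L$ on $A$, and we can take $\Theta$ of the form \eqref{section}, keeping only the non-zero terms. The Hermitian form of $L$ is semi-positive, and the $\theta_k$ are invariant under translation by its kernel \cite[\S 3]{Mum}. This kernel stabilizes $D$, so it is zero. Thus the $\theta_k$ are theta functions for a positive definite form.

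The exponential sum
\[
\sum_k\theta_k(z)\,e^{k\cdot w}-e^{w'}
\]
on $E\times\bC^r\times\bC$ vanishes on the image of $(f,u)$. We claim that it obstructs every $v=(z_0,w_0,w_0')\neq0$.

Suppose that there is only one class. Comparing with the last term, for which $d_j=0$, we find $z_0=0$ and $k\cdot w_0=w_0'$ for all $k$. Then $\exp(0,\bC w_0)$ stabilizes $D$. So $w_0=0$ and $v=0$, which is excluded.

Hence some class $I$ does not contain the last term. The function $\Theta_I(\cdot,0)$ represents a non-zero algebraic section on $G$, so it does not vanish identically on $f(\cY)$. Thus $I$ is active, and the claim is proved.

By Theorem \ref{const} the map $f$ is constant. Then $G$ is a point, which contradicts $D\neq0$.
\end{proof}

\section{Area, Capacity and Volume Growth}

\subsection{Arbitrary sources}

\begin{proof}[Proof of Theorem \ref{area}]
Let $Z=\exp^{-1}(X)$. We use equations of $X$ of the form \eqref{section}, with $L$ sufficiently ample. If none of them obstructed a vector $v\neq0$, the computation in the proof of Theorem \ref{graph} would show that $\exp(\bC v)$ stabilizes $X$. So Theorem \ref{hardy} applies.

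For these sums, each $\Theta_I(\cdot,u)$ represents a translate of an algebraic section on $G$. Hence the zero set of $c_I$ is the preimage of an algebraic subset of $G$. When $I$ is active, this subset does not contain $X$. Therefore $Z\cap\{W=0\}=\exp^{-1}(X')$ with $X'\subsetneq X$ algebraic. By \eqref{H}, the form
\[
\omega_X:=\frac{\ep^2}{\sup W}\,W\,dd^ct
\]
has the required properties.
\end{proof}

The weight on the right hand side of \eqref{H} also gives information on transcendental varieties which are not assumed to be parabolic. We denote by $B_R$ the Euclidean ball of radius $R$ in $\Lie(G)$.

\begin{corollary}\label{volume}
Let $X$ and $X'$ be as in Theorem \ref{area}. There exists $\ep>0$ with the following property. Let $V\subset\exp^{-1}(X)$ be a closed irreducible analytic set of dimension $p\geq1$, not contained in $\exp^{-1}(X')$. If
\[
\Vol(V\cap B_R)=O(R^{2p+\delta})
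\]
for some $\delta>0$, then $\delta\geq\ep$.
\end{corollary}

\begin{proof}
We keep $\ep$ and $W$ from the preceding proof. Let $M\to V$ be a resolution of singularities and let $T=(dd^ct)^{p-1}$. Since $t\geq0$, we have $\sigma\leq\Delta(t+t^2/2)$. The Chern--Levine--Nirenberg inequality gives, for $R\geq2$,
\[
\int_{|x|<R}\sigma\leq C(\log R)^{p+1}R^{-2p}\,\Vol(V\cap B_{2R}).
\]
As $\rho\geq|x|$, the integral $\int\rho^{-2\delta}W\sigma$ is finite. It is also positive. We apply \eqref{H} to $h=\max(\rho^{-\delta}-\tau,0)$, for which $|dh|^2\leq\delta^2\rho^{-2\delta}\sigma$. Letting the constant $\tau>0$ tend to zero, we get $\ep^2\leq\delta^2$.
\end{proof}

In a simple abelian variety every proper subvariety has finite stabilizer. So in this case, a closed irreducible analytic set of positive dimension which satisfies the volume bound for all $\delta>0$ has Zariski dense image.

\subsection{A few examples}

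\noindent(1) Theorems \ref{main}, \ref{lang} and \ref{graph} apply to the complement of any closed polar set in a compact Riemann surface, and to parabolic surfaces of infinite genus, however fast their topology grows. They also apply to the regular part of an irreducible hypersurface
\[
w^d+a_1(z)w^{d-1}+\dots+a_d(z)=0
\]
with arbitrary entire coefficients. Indeed, for a bounded psh function the maximum over the fibers of $(z,w)\mapsto z$ is constant, and the maximum principle then applies. Thus the conditions placed on such hypersurfaces in \cite[\S 5.1]{PS} can be dropped.
\smallskip

\noindent(2) For $n\geq2$ the hypersurface
\[
e^{z_1}+\dots+e^{z_n}=1
\]
is the maximal abelian covering of the complement of $n+1$ hyperplanes in general position in $\bP^{n-1}$. By Lin's theorem its bounded holomorphic functions are constant, see \cite[Theorem 1.6]{LZ}. By Corollary \ref{borel} it carries a non-constant bounded psh function. The case $n=2$ is the theorem of \cite{LM, MS}.
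\smallskip

\noindent(3) In Theorem \ref{main} the map must lift to $\Lie(G)$, as a curve of genus two in its Jacobian shows. Maps to $G$ which satisfy $(\dagger)$ but do not lift are covered by \cite{PS} and not by our results.
\smallskip

\noindent(4) In Theorem \ref{lang} the logarithm $u$ is needed. Let $f$ be an entire curve with $\Theta\circ f\not\equiv0$. Then $\bC\setminus\{\Theta\circ f=0\}$ is parabolic, and its image omits $D$. Its finite coverings are parabolic too, so the existence of an $m$-th root of $\Theta\circ f$ would not suffice, whatever the fixed integer $m$.

\end{document}
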